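\documentclass[11pt,letterpaper]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\SO}{SO}

\begin{document}
\title[Pinched manifolds without nonpositively curved Einstein metrics]{Almost hyperbolic four-manifolds without nonpositively curved Einstein metrics}
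\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that there are closed four-manifolds with sectional curvature arbitrarily close to $-1$ which are not homotopy equivalent to any closed Einstein manifold of nonpositive sectional curvature.
\end{abstract}

\maketitle

\section{Introduction}

In dimensions two and three, negative sectional curvature on a closed manifold can always be improved to constant curvature. Gromov and Thurston \cite{GT87} discovered that in higher dimensions this fails, however close the curvature is to $-1$. Further examples are due to Farrell--Jones \cite{FJ89} and Ontaneda \cite{O20}. The natural substitute for a hyperbolic metric is an Einstein metric of negative sectional curvature. This leads to the problem whether every closed negatively curved manifold carries such a metric, at least under a pinching condition that depends only on the dimension.

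Min-Oo \cite{MO90} and Ye \cite{Ye93} used the Ricci flow to deform pinched metrics to Einstein metrics, but their hypotheses involve more than the dimension and the pointwise curvature; see also \cite{HJ22}. Farrell and Ontaneda \cite{FO05} showed that in dimensions $n>10$ the flow cannot perform such a deformation for all pinched metrics in a continuous way. Their examples are metrics on hyperbolic manifolds, so they do not bear on existence. On the positive side, Fine--Premoselli \cite{FP20} in dimension four, and Hamenst\"adt--J\"ackel \cite{HJ24} in all dimensions $n\geq4$, found negatively curved Einstein metrics on Gromov--Thurston manifolds. We refer to \cite{And10,LeB26} for the known obstructions to Einstein metrics in dimension four. To our knowledge, none of them has been made to apply to a negatively curved manifold.

In this article we answer the problem in the negative.

\begin{theorem}\label{main}
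For every $\epsilon>0$ there are infinitely many homotopy types of closed smooth four-manifolds $X$ such that the following hold.
\begin{enumerate}
\item $X$ has a Riemannian metric with $|\sec+1|\leq\epsilon$.
\item No closed Einstein manifold of nonpositive sectional curvature is homotopy equivalent to $X$.
\end{enumerate}
\end{theorem}

In particular, no normalized Ricci flow on $X$ converges to a metric of nonpositive curvature. The examples are covers of arithmetic hyperbolic manifolds, branched along two totally geodesic surfaces which cross at a very small angle.

The theorem does not exclude Einstein metrics with some positive curvature, and its proof uses the four-dimensional Gauss--Bonnet formula. We therefore leave the following open.

\begin{question}
Do these manifolds admit any Einstein metric? Does Theorem \ref{main} hold in dimensions $n\geq5$?
\end{question}

\subsection{Sketch of proof}

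The starting point is the main idea of \cite{HJ24}: by subgroup separability, the branch locus can be kept fixed while its collar becomes arbitrarily wide. In \cite{HJ24} this makes the $L^2$-error of one approximate Einstein metric small. Here it gives $L^2$-control of \emph{every} nonpositively curved Einstein metric.

Our branched covers $X_k$ consist of a fixed compact piece and a hyperbolic part, which contains longer and longer portions of a fixed hyperbolic end $\cE$. By the Gauss--Bonnet formula, the volume of a metric with $\Ric=-3g$ on $X_k$ exceeds the volume of the hyperbolic part by at most a constant independent of $k$. The natural map of Besson--Courtois--Gallot \cite{BCG95} is then an isometry up to a bounded $L^2$-error. As $k\to\infty$ we obtain a complete Einstein manifold $Y$ with an end asymptotic to $\cE$.

We then show that $Y$ is almost isometric to $\cE$ down to a \emph{universal} depth. For this we localize the comparison between volume growth and the Yamabe constant at infinity, due to Dutta--Javaheri \cite{DJ10} and Li--Qing--Shi \cite{LQS17}. Related blow-up arguments and Liouville theorems appear in \cite{CG18,MWYZ26}.

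If the crossing angle is small, then at this depth $\cE$ contains the product of a long interval with a null-homotopic holed torus of bounded size. In nonpositive curvature, loops on the torus bound discs of bounded size. From these discs we build two spheres with intersection number one in the universal cover of $Y$, which is impossible. Linking was used in a different way as an obstruction to nonpositive curvature in \cite{DJL12}.

\subsection{Structure of the article}
Section \ref{sec:prelim} collects background material. In Section \ref{sec:construction} we construct the manifolds and their pinched metrics. The limit $Y$ is obtained in Section \ref{sec:limit}. Section \ref{sec:fillings} contains the universal estimate and the proof of Theorem \ref{main}.

\section{Preliminaries}\label{sec:prelim}

We call a complete Riemannian four-manifold \emph{admissible} if $\Ric=-3g$ and $\sec\leq0$. Then $\sec\geq-3$, and all derivatives of the curvature are bounded by universal constants. Hence the pointed universal covers of admissible manifolds form a precompact family in the smooth topology. A \emph{universal} constant depends on none of the manifolds under discussion.

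\subsection{Hyperbolic ends}\label{subsec:ends}

Let $Y_0$ be a convex cocompact hyperbolic four-manifold with injectivity radius at least $50$. A \emph{core} is a compact domain $C_0\subset Y_0$ with smooth boundary whose preimage in $\bbH^4$ is convex. Compact convex sets have arbitrarily small neighborhoods which are cores \cite{PP12}. Suppose that $\partial C_0$ is connected. A \emph{model end} is a connected finite cover $\cE$ of $Y_0\setminus\operatorname{int}C_0$. If $r$ is the distance to $C_0$, then
\[
\cE=N\times[0,\infty),\qquad g_0=dr^2+e^{2r}\gamma_r,
\]
where $\gamma_r$ is a polynomial in $e^{-2r}$ whose constant term $\gamma$ is a metric on $N$. We put $\cE_\rho=\{r\geq\rho\}$. The principal curvatures of the level sets of $r$ lie between $\tanh r$ and $\coth r$.

For $y_0\in N$ choose upper half-space coordinates $(y,z)\in\bbR^3\times(0,\infty)$ in which the ray $\{y_0\}\times[0,\infty)$ is $\rho\mapsto(0,e^{-\rho})$. The lifted core contains $(0,1)$ and misses the open unit half-ball. The half-ball of radius $1/2$ has its nearest point projection within distance $10$ of $(0,1)$, so it embeds in $\cE$. We call it the \emph{standard chart} at $y_0$. Comparing $r$ with the distances to $(0,1)$ and to the unit hemisphere gives, with universal constants,
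\begin{equation}\label{eq:chart}
r=-\log z+O(|y|^2+z^2),\qquad \gamma=e^{2w}|dy|^2,\quad w=-\lim_{z\to0}(r+\log z)=O(|y|^2).
\end{equation}
In particular, the distance between the point $(y,\rho)\in N\times[0,\infty)$ and the point with coordinates $(y,e^{-\rho})$ tends to zero uniformly as $y\to0$ and $\rho\to\infty$.

\begin{definition}
A \emph{filling} of $\cE$ is a connected admissible manifold $(Y,g)$ which contains some $\cE_R$ as a closed subset, with $|\nabla^j(g-g_0)|=O(e^{-5r/2})$ for $j\leq2$.
\end{definition}

The complement of $\cE_R$ need not be compact, and we require no bound on $R$ or on the implied constants.

\begin{lem}[From $L^2$ to decay]\label{lem:decay}
Let $g=g_0+h$ be a metric on $\cE_R$ with $\Ric(g)=-3g$ such that $\id:(\cE_R,g)\to(\cE_R,g_0)$ is harmonic. If $h\in L^2$, and $h$ and all its derivatives are bounded, then $|\nabla^jh|=O(e^{-5r/2})$ for $j\leq2$.
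\end{lem}

\begin{proof}
By interpolation, $h$ and its derivatives tend to zero at infinity. In this gauge the Einstein equation is
\[
Lh:=(\Delta_L+6)h=\nabla^*\nabla h-2h+2(\tr h)g_0=h*\nabla^2h+\nabla h*\nabla h+h*h,
\]
where the coefficients on the right depend smoothly on $h$. Koiso's Weitzenb\"ock formula \cite{Koi78} gives $\int|\nabla k|^2\geq4\int|k|^2$ for compactly supported trace-free $k$. Thus $L\geq2$ on compactly supported tensors.

Test the equation with $\zeta^2\min(e^{5r/2},m)h$, where $\zeta$ is a cutoff function which is supported far out in the end and equals one near infinity. Since $(5/4)^2<2$, and since the nonlinear terms can be absorbed there, letting $m\to\infty$ gives $e^{5r/4}h\in L^2$. By interior estimates, $h$ and its derivatives are $O(e^{-5r/4})$. Hence $Lh=O(e^{-5r/2})$ in $C^{0,\alpha}$.

By \cite[Theorem C, Propositions D and 6.5]{Lee06}, on an asymptotically hyperbolic four-manifold the conditions $h=O(e^{-ar})$ in $C^{2,\alpha}$ and $Lh=O(e^{-a'r})$ in $C^{0,\alpha}$, with $0<a<a'<3$, imply $h=O(e^{-a'r})$ in $C^{2,\alpha}$. We apply this to $\zeta h$ on any asymptotically hyperbolic extension of $\cE_R$.
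\end{proof}

\subsection{Almost isometries}

A local diffeomorphism $F$ into a hyperbolic manifold $(E,g_0)$ is \emph{$\theta$-isometric} if $\|F^*g_0-g\|_{C^2}\leq\theta$. A Borel map $F$ from a subset of an admissible manifold to $E$ is \emph{$\eta$-regular at $x$} if $|\sec+1|\leq\eta$ on $B(x,2)$ and
\[
d\big(F(\exp_xv),\exp_y(Ov)\big)\leq\eta\quad\text{for }|v|\leq2.
\]
Here $O$ is some linear isometry, and $y$ is the center of an embedded ball of radius $10$ in $E$.

\begin{lem}[Smoothing]\label{lem:smooth}
For every $\theta>0$ there is $\eta>0$ with the following property. The injectivity radius at $\eta$-regular points of $F$ is at least $1/2$, and on a neighborhood of these points there is a $\theta$-isometric map $F'$ with $d(F,F')\leq\theta$.
\end{lem}

\begin{proof}
If a nontrivial deck transformation moves a lift of $x$ by less than $1$, then one of its powers moves it by an amount in $[1,2]$. This contradicts $\eta$-regularity for $\eta<1/2$.

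To define $F'$, view $F$ locally as a map to the hyperboloid in $\bbR^{4,1}$, convolve it with a fixed radial bump function of radius $1/10$, and normalize. Replacing $F$ by $\exp_y\circ O\circ\exp_x^{-1}$ changes the result by $O(\eta)$ in $C^3$. As $\eta\to0$, the metric converges smoothly to the hyperbolic one in normal coordinates, and for the hyperbolic metric the procedure reproduces isometries.
\end{proof}

We write $\SO$ for the set of orientation preserving linear isometries between two tangent spaces. If $F$ is a Lipschitz map between oriented four-manifolds and $V$ is an $H^1_0$ vector field along $F$, then the first variation of $\int F^*d\!\vol$ vanishes. This is the Piola identity
\begin{equation}\label{eq:piola}
\int\langle\cof dF,\nabla V\rangle=0.
\end{equation}
As in \cite{FJM02}, we use it together with the estimate $|D-\cof D|\leq C\dist(D,\SO)$, valid on bounded sets of linear maps $D$.

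\subsection{Subgroup separability}

We model $\bbH^4$ on the form $q=-\sqrt2x_0^2+x_1^2+\dots+x_4^2$. Fix a finite index subgroup $\Gamma$ of the cocompact lattice $\SO_0(q,\bbZ[\sqrt2])$ whose nontrivial elements move every point by at least $100$.

\begin{thm}[Bergeron--Haglund--Wise \cite{BHW11}]\label{thm:BHW}
Every convex cocompact subgroup of $\Gamma$ is an intersection of finite index subgroups.
\end{thm}

\section{Branched covers along crossing surfaces}\label{sec:construction}

Let $o\in\bbH^4$ be the point on the $x_0$-axis, and let $\delta>0$ be a small rational number. In $T_o\bbH^4$ put
\[
v_1=e_1,\qquad v_2=e_1+\delta e_2,\qquad v_3=e_3,\qquad v_4=e_4.
\]
For $I\subset\{1,2,3,4\}$ let $V_I$ be the totally geodesic subspace through $o$ spanned by the $v_i$, $i\in I$. The planes $V_{13}$ and $V_{24}$ meet only at $o$, but they stay close along a long segment of the geodesic $V_1$.

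\begin{prop}[A fixed branch locus with wide collars]\label{prop:collars}
There are a convex cocompact quotient $Y_0$ of $\bbH^4$ by a subgroup of $\Gamma$, a core $C_0$, and closed embedded oriented totally geodesic surfaces $\Sigma_1,\Sigma_2\subset C_0$, possibly disconnected, with the following properties.
\begin{enumerate}
\item[(i)] The union $Z=\Sigma_1\cup\Sigma_2$ is connected. The core $C_0$ is a regular neighborhood of $Z$, and it lies within a universal distance $c_0$ of $Z$.
\item[(ii)] The ball of radius $1/\delta$ about each point of $\Sigma_1\cap\Sigma_2$ is isometric to $B(o,1/\delta)$, with $\Sigma_1,\Sigma_2$ corresponding to $V_{13},V_{24}$.
\item[(iii)] For every $k$, the $k$-neighborhood of $C_0$ embeds isometrically in a finite cover $M_k$ of $\Gamma\backslash\bbH^4$ in which $\Sigma_1$ and $\Sigma_2$ are null-homologous mod $2$.
\end{enumerate}
\end{prop}

\subsection{Arrangements}

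Let $G_I<\Gamma$ be the subgroup which fixes pointwise the orthogonal complement in $\bbR^{4,1}$ of the span of $V_I$. It acts cocompactly on $V_I$, and $G_J\subset G_I$ for $J\subset I$.

Let $\cJ$ be a family of subsets of $\{1,2,3,4\}$ which is closed under taking subsets. A \emph{system} on $\cJ$ consists of finite index subgroups $\Gamma_I<G_I$, $I\in\cJ$, with $\Gamma_J\subset\Gamma_I$ for $J\subset I$. It is \emph{$R$-good} if
\begin{equation}\label{eq:good}
J,J'\subset I\in\cJ,\quad \sigma\in\Gamma_I,\quad d(V_J,\sigma V_{J'})\leq R\quad\Longrightarrow\quad\sigma\in\Gamma_J\Gamma_{J'}.
\end{equation}
Then the manifolds $S_J=\Gamma_J\backslash V_J$, $J\subset I$, embed in $S_I$, and $S_J\cap S_{J'}=S_{J\cap J'}$. Let $K=\bigcup_{I\in\cJ}S_I$ with its length metric. The following is a combination theorem in the spirit of \cite{BC08}.

\begin{lem}\label{lem:combination}
There is $c=c(\delta)>1$ such that for every $R$-good system with $R\geq c^2$, the developing map $\tilde K\to\bbH^4$ is a $c$-bilipschitz embedding. In particular, the $\Gamma_I$ generate a convex cocompact group $\Lambda\cong\pi_1(K)$. Moreover, if $J,J'\in\cJ$, $\sigma\in\Lambda$ and $d(V_J,\sigma V_{J'})\leq R/c$, then $\sigma\in\Gamma_J\Gamma_{J'}$.
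\end{lem}

\begin{proof}
By linear algebra there is $\lambda=\lambda(\delta)\geq1$ such that $d(p,V_{J\cap J'})\leq\lambda\, d(p,V_{J'})$ for all $p\in V_J$. Hence the length metric of the contractible set $A=\bigcup_{I\in\cJ}V_I$ is at most $2\lambda+1$ times the metric of $\bbH^4$.

We claim that every path $\alpha_1\cdots\alpha_m$ in $K$ of length at most $R/\lambda^4$, with $\alpha_i\subset S_{I_i}$, has a lift to $A$ with $\alpha_i\subset V_{I_i}$. Put $J_i=I_1\cap\dots\cap I_i$. Suppose that $\alpha_1\cdots\alpha_i$, of length $\ell_i$, has been lifted, and that its endpoint $p$ satisfies
\[
d(p,V_{J_i})\leq\lambda^{4-|J_i|}\ell_i.
\]
With $J=I_i\cap I_{i+1}$ we have $p\in\sigma V_J$ for some $\sigma\in\Gamma_{I_i}$. By \eqref{eq:good} we may take $\sigma\in\Gamma_{J_i}$. This group preserves $V_{I_1},\dots,V_{I_i}$ and $V_{J_i}$, so after translating the lift by $\sigma^{-1}$ we have $p\in V_J$. We can now continue in $V_{I_{i+1}}$, and the distance bound persists by the choice of $\lambda$. This proves the claim.

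It follows that geodesics of $\tilde K$ develop to paths which are $(2\lambda+1)$-bilipschitz on segments of length $R/\lambda^4$. For large $R$, the local-to-global principle for quasi-geodesics \cite[Chapter 3]{CDP90} gives the first assertion, with a constant depending only on $\lambda$.

For the last assertion, enlarge $c$ so that $V_J$ and $\sigma V_{J'}$ are joined in $\tilde K$ by a path of length at most $R/\lambda^4$. Apply the claim with $I_1=J$ and $I_m=J'$. All translations used lie in $\Gamma_J$, and therefore $\sigma\in\Gamma_J\Gamma_{J'}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:collars}]
\emph{Step 1: The covers.} Consider an $R$-good system with $R\geq c^2$ inside a finite index subgroup $\Gamma'<\Gamma$, and a set $I\notin\cJ$ whose proper subsets all lie in $\cJ$. Let $\Lambda_I$ be generated by the $\Gamma_J$, $J\subsetneq I$. Only finitely many double cosets $\Gamma_J\sigma\Gamma_{J'}\subset G_I$ with $J,J'\subsetneq I$ satisfy $d(V_J,\sigma V_{J'})\leq R/c$. By Lemma \ref{lem:combination} and Theorem \ref{thm:BHW}, some finite index subgroup $\Gamma_I<G_I\cap\Gamma'$ contains $\Lambda_I$ and misses those of them which are not in $\Lambda_I$. The enlarged system is $R/c$-good.

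Start with $\cJ=\{\emptyset\}$ and with $R$ very large in terms of $\delta$. First add the subsets of $\{1,3\}$ and $\{2,4\}$. This gives a convex cocompact group $\Lambda_0=\pi_1(S_{13}\vee S_{24})$, which stays fixed. By Theorem \ref{thm:BHW} it is the intersection of a decreasing sequence of finite index subgroups $\Gamma^{(j)}<\Gamma$. Complete the system inside each $\Gamma^{(j)}$. Every compact subset of $\Lambda_0\backslash\bbH^4$ embeds in the resulting manifold $S_{1234}$ once $j$ is large.

In $S_{1234}$ we have transverse intersections
\[
S_{13}=S_{123}\cap S_{134},\qquad S_{24}=S_{124}\cap S_{234}.
\]
Pass to the $(\bbZ/2)^2$-cover defined by the classes dual to $S_{123}$ and $S_{124}$. The preimages $\Sigma_1,\Sigma_2$ of $S_{13},S_{24}$ are null-homologous mod $2$, since their dual classes are cup products with a vanishing factor. The restriction of this cover to $S_{13}\vee S_{24}$ does not depend on $j$. It is connected, as one sees by evaluating the two classes on the circles $S_3$ and $S_4$. Let $Y_0$ be the corresponding cover of $\Lambda_0\backslash\bbH^4$. After renumbering, (iii) holds for any core.

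\smallskip\noindent
\emph{Step 2: The core.} By Lemma \ref{lem:combination}, every ball of radius $R'$ in $\bbH^4$ meets the preimage $\tilde Z$ of $Z$ inside one plane of $\tilde Z$, or inside one crossing pair of planes. Moreover, distinct crossing points are more than $2R'$ apart. Here $R'$ can be made arbitrarily large while $c$ stays fixed. This gives (ii).

A geodesic with endpoints on $\tilde Z$ stays within a distance $D(c)$ of $\tilde Z$. So the endpoints of a subsegment of length $R'\gg D(c)$ are within $D(c)$ of a single plane or crossing pair. Such a set is quasiconvex with a universal constant. Hence the geodesic, and therefore the convex hull of $\tilde Z$, stays within a universal distance of $\tilde Z$. Let $C_0$ be a core slightly larger than the quotient of this hull.

For $p\notin\tilde Z$, the nearest points on $\tilde Z$ form a set of universally bounded diameter. They thus lie on one plane or on one crossing pair. In the second case, moving radially away from the crossing point increases the distance to both planes. So $d(\cdot,Z)$ has no critical points on $Y_0\setminus Z$ in the sense of Grove--Shiohama. A partition of unity gives a vector field along which this function increases and which equals $\nabla r$ outside a compact set. Its flow shows that $C_0$ is a regular neighborhood of $Z$.
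\end{proof}

\subsection{The manifolds and their pinched metrics}

By (iii) there is a class in $H^1(M_k\setminus\Sigma_i;\bbZ/2)$ which is nonzero on the meridians of $\Sigma_i$. These two classes define a $(\bbZ/2)^2$-cover $X_k\to M_k$ branched along $Z$. Near the crossing points it is modeled on $(z_1,z_2)\mapsto(z_1^2,z_2^2)$, so $X_k$ is a closed oriented smooth manifold. After passing to a subsequence, the branched cover $C\to C_0$ is independent of $k$. We write
\[
X_k=C\cup_NE_k,\qquad N=\partial C.
\]
The manifold $E_k$ is hyperbolic, and its part $\{r\leq k\}$ is that of a fixed model end $\cE$. Since the surfaces $\Sigma_i$ have flat normal bundles, $C$ is a plumbing of disc bundles of Euler number zero over the components of their preimages $\hat\Sigma_i$. By the Gauss--Bonnet formula for $M_k$,
\begin{equation}\label{eq:euler}
\frac{4\pi^2}{3}\chi(X_k)-\vol(E_k)\quad\text{is independent of }k.
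\end{equation}
In particular, $\chi(X_k)\to\infty$.

\begin{prop}[Pinching]\label{prop:pinching}
If $\delta$ is small, then $X_k$ has metrics whose sectional curvature tends to $-1$ uniformly as $k\to\infty$.
\end{prop}

\begin{proof}
We first realize $C$ as a core of a convex cocompact hyperbolic manifold; compare \cite{GLT88}. Give the Riemann surfaces $\hat\Sigma_i$ their hyperbolic metrics. The maps $\hat\Sigma_i\to\Sigma_i$ branch only at crossing points, and they are $1$-Lipschitz by the Schwarz lemma. By (ii), distinct lifts of crossing points to the universal cover of a component of $\hat\Sigma_i$ are therefore at least $1/\delta$ apart.

Develop the universal cover of $\hat\Sigma_1\cup\hat\Sigma_2$, which is a tree of hyperbolic planes, equivariantly into $\bbH^4$. We do this so that the surfaces have trivial normal holonomy and the planes cross \emph{orthogonally}, with the signs prescribed by $C$. For small $\delta$ the local-to-global principle shows that this is a bilipschitz embedding with a universal constant. By the argument of Step 2 above, the quotient has a core diffeomorphic to the plumbing $C$.

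The end of this quotient is $N\times[0,\infty)$ with a metric $dr^2+e^{2r}\gamma'_r$. We interpolate slowly, as in \cite{GT87,FJ89}. Let $\beta$ be a cutoff function which equals $0$ on $[0,1/3]$ and $1$ on $[2/3,1]$, and use
\[
dr^2+e^{2r}\big((1-\beta(r/k))\gamma_r'+\beta(r/k)\gamma_r\big)
\]
on $N\times[0,k]\subset X_k$. For $k/3\leq r\leq2k/3$, the metrics in the bracket form a precompact family, and their $r$-derivatives tend to zero smoothly as $k\to\infty$. By the Gauss, Codazzi and Riccati equations the curvature tends to $-1$ there. Elsewhere it equals $-1$.
\end{proof}

\section{From closed Einstein manifolds to fillings}\label{sec:limit}

In this section $\delta$ is fixed, and we prove the following.

\begin{prop}\label{prop:limit}
Suppose that for infinitely many $k$ some closed admissible manifold is homotopy equivalent to $X_k$. Then $\cE$ has a filling $Y$ such that $\pi_1(N)\to\pi_1(Y)$ vanishes on the kernel of $\pi_1(N)\to\pi_1(C)$.
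\end{prop}

Denote the admissible manifold by $(X,g)$, suppressing $k$. \emph{Bounded} will mean bounded independently of $k$. The Gauss--Bonnet formula $8\pi^2\chi(X)=\int_X(6+|W|^2)$ and \eqref{eq:euler} show that
\begin{equation}\label{eq:budget}
\vol(X,g)-\vol(E_k)\quad\text{is bounded from above.}
\end{equation}
For hyperbolic four-manifolds, the same combination of Gauss--Bonnet with the natural map gives uniqueness of the Einstein metric \cite{BCG95}.

\subsection{The natural map}

The cone metric on $X_k$ need not be nonpositively curved, so we use a different target. Let $\hat X=E_k\cup C_0$ be obtained from $X_k$ by identifying points of $C$ with the same image in $C_0$. Locally, $\hat X$ consists of hyperbolic balls glued along a convex subset. By Reshetnyak's theorem \cite[II.11]{BH99} it is locally CAT($-1$). Let $r$ be the distance to $C_0$, and let $f:X\to X_k\to\hat X$ be the composition of a homotopy equivalence with the quotient map. It has degree one over the interior of $E_k$.

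We work on universal covers. For $s\in(3,4)$ let $\mu_x$ be the probability measure proportional to $e^{-sd(x,\xi)}d\!\vol(\xi)$, which exists by Bishop's inequality. Put $b_\xi(y)=\log\cosh d(y,f(\xi))$. Along geodesics, $b_\xi''\geq1-(b_\xi')^2>0$ in the weak sense. So $\mathcal B_x=\int b_\xi\,d\mu_x(\xi)$ has a unique minimum point $F(x)$. This defines a continuous map $F:X\to\hat X$ homotopic to $f$.

On $\{r\geq10\}$ the functions $b_\xi$ have universal $C^{1,1}$-bounds, because geodesics from this region begin in a hyperbolic ball of radius $10$. On $\Omega=F^{-1}\{r>20\}$ define
\[
H_x=\int\nabla b_\xi\otimes\nabla b_\xi\,d\mu_x(\xi),
\]
with the gradients taken at $F(x)$. Then $\tr H_x<1$. We measure the failure of $F$ to be an isometry by
\[
e(x)=\begin{cases}\min\{1,\dist(dF_x,\SO)^2\}&\text{if $x\in\Omega$ and $H_x\leq\frac12\id$,}\\ 1&\text{otherwise.}\end{cases}
\]

\begin{lem}[Bounded $L^2$-error]\label{lem:natural}
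The map $F$ is locally Lipschitz on $\Omega$. There are universal constants $\rho_*,L>0$ such that $F$ is $L$-Lipschitz on $B(x,\rho_*)$ whenever $e(x)<1$. If $s=s(k)$ is close enough to $3$, then $|\Jac F|\leq2$ on $\Omega$, and the numbers
\[
\int_Xe\qquad\text{and}\qquad\int_\Omega|\Jac F|-\vol\{r>20\}
\]
are bounded.
\end{lem}

\begin{proof}
The logarithm of the density of $\mu_x$ is $8$-Lipschitz in $x$. Hence $\nabla\mathcal B_x(y)$ and $\int\nabla b_\xi\otimes\nabla b_\xi(y)\,d\mu_x$ are Lipschitz in $(x,y)$, with universal constants. Since
\[
\Hess\mathcal B_x\geq\id-\int\nabla b_\xi\otimes\nabla b_\xi\,d\mu_x>0,
\]
the first two assertions follow.

Let $x\in\Omega$ be a point of differentiability at which $D=dF_x$ is invertible. Put $n_\xi=\nabla_xd(x,\xi)$ and
\[
H'=\int n_\xi\otimes n_\xi\,d\mu_x,\qquad Av=\int\langle n_\xi,v\rangle\nabla b_\xi\,d\mu_x.
\]
Then $\tr H'=1$, and $A=H^{1/2}OH'^{1/2}$ with $\|O\|\leq1$ by the Cauchy--Schwarz inequality. Take difference quotients in $\nabla\mathcal B_x(F(x))=0$ and use the Hessian bound. This gives
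\[
\langle(\id-H)Dv,Dv\rangle\leq s\langle Av,Dv\rangle.
\]
So the symmetric part of $P=(\id-H)^{-1/2}sAD^{-1}(\id-H)^{-1/2}$ is at least $\id$, and
\[
\det D=s^4\,\frac{\det H^{1/2}}{\det(\id-H)}\,\det H'^{1/2}\,\frac{\det O}{\det P}.
\]
With a universal $c>0$, the factors satisfy
\begin{gather*}
\frac{\det H^{1/2}}{\det(\id-H)}\leq\frac{16}{81}\big(1-c|H-\tfrac14\id|^2\big),\qquad
\det H'^{1/2}\leq\frac1{16}\big(1-c|H'-\tfrac14\id|^2\big),\\
|\det O|\leq1-c|O^*O-\id|,\qquad \det P\geq1+c\min\{1,|P-\id|^2\}.
\end{gather*}
The first inequality is \cite[Appendix B]{BCG95} when $\tr H=1$, and it follows by scaling when $\tr H<1$. The others are elementary.

Put $\kappa=1-(3/s)^4\Jac F$ on $\Omega$ and $\kappa=1$ elsewhere. We conclude that $|\Jac F|\leq(s/3)^4$ and $e\leq C(\kappa+(s-3)^2)$ almost everywhere. As $F$ has degree one,
\[
\int_X\kappa=\vol(X)-(3/s)^4\vol\{r>20\}.
\]
The lemma now follows from \eqref{eq:budget}.
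\end{proof}

\subsection{An almost isometric collar}

\begin{lem}\label{lem:collar}
Let $\theta>0$ be small. After passing to a subsequence, there are $R$, a sequence $R_k\to\infty$, domains $D_k\subset X$ and $\theta$-isometric diffeomorphisms
\[
F':D_k\to A_k:=\{R\leq r\leq R_k\}\subset\cE
\]
such that on $D_k$ the map $F$ is locally $L$-Lipschitz and $d(F,F')\leq\theta$.
\end{lem}

\begin{proof}
Let $\bar e(x)$ be the integral of $e$ over the ball of radius $4$ about a lift $\tilde x$ of $x$ to the universal cover. By Fubini's theorem and Bishop's inequality, $\int_X\bar e$ is bounded. Put $G=\{\bar e\leq\varepsilon_0\}$. For fixed $\varepsilon_0$, the volume of $X\setminus G$ is bounded.

Given $\eta$, we claim that $F$ is $\eta$-regular on $G$ if $\varepsilon_0$ is small. Indeed, for $x\in G$ the points with $e<1$ are $\rho_*/2$-dense in $B(\tilde x,3)$, so $F$ is $L$-Lipschitz on this ball. Compose with the developing map to $\bbH^4$ and take a limit as $\varepsilon_0\to0$. The limit map is $1$-Lipschitz, it has Jacobian one by weak continuity of determinants, and it is harmonic by \eqref{eq:piola}. Hence it is a smooth local isometry, and the claim follows. Lemma \ref{lem:smooth} now gives a $\theta$-isometric map $F'$ near $G$.

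At $x\in\partial G$ we have $\bar e(x)=\varepsilon_0$, and the injectivity radius is at least $1/2$. Therefore $\int_{B(x,4)}e\geq c\varepsilon_0$. By volume comparison, $\partial G$ is covered by a bounded number of unit balls centered in $\partial G$. So $F'(\partial G)$ is covered by a bounded number of balls of radius $3$. Along a subsequence, $r$ either stays bounded or tends to infinity on each of them. Thus $F'(\partial G)$ misses $A_k$ for suitable $R>30$ and $R_k\to\infty$, $R_k\leq k/2$.

Then $F'$ maps $D_k=G\cap F'^{-1}(A_k)$ to $A_k$ as a covering with $m\geq0$ sheets. Let $A_k'=\{R+1\leq r\leq R_k-1\}$, whose volume tends to infinity. The map $F$ hits every point of $\{r>20\}$, and $F(\Omega\setminus G)$ has bounded volume. Hence $m\geq1$ for large $k$. Since $F$ is close to $F'$, it takes each value in $A_k'$ at least $m$ times. By Lemma \ref{lem:natural} and the area formula, $(m-1)\vol(A_k')$ is bounded. So $m=1$ for large $k$.
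\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:limit}]
\emph{Step 1: Harmonic gauge.} Fix a small universal $\theta$, and let $p:\cE\to Y_0$ be the projection. Let $\psi:D_k\to Y_0$ be the energy minimizing map homotopic to $p\circ F$ relative to the boundary.

Consider two maps $\psi_0,\psi_1$ into $Y_0$ joined by a geodesic homotopy whose tracks have length $\varphi$. For an orthonormal frame $\epsilon_i$, let $J_i$ be the Jacobi field along the track with boundary values $d\psi_0(\epsilon_i)$ and $d\psi_1(\epsilon_i)$. Put
\[
\mathcal I=\sum_i\langle J_i',J_i\rangle\big|_0^1=\sum_i\int_0^1\big(|J_i'|^2+\varphi^2|J_i^\perp|^2\big)\geq\varphi\tanh\varphi\sum_i|J_i^\perp(0)|^2.
\]
If the maps are smooth, with tension fields $\tau_0,\tau_1$, then $\frac12\Delta\varphi^2\geq\mathcal I-\varphi(|\tau_0|+|\tau_1|)$ by \cite{SY79}, where $\Delta=\tr\Hess$. Apply this to $p\circ F'$ and $\psi$. Since $|\tau_0|\leq C\theta$, the maximum principle gives $d(\psi,p\circ F')\leq C\theta$. So $\psi$ lifts to a map $D_k\to\cE$ close to $F'$, which we still call $\psi$.

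Now take $\psi_0=F$ and $\psi_1=\psi$, so that $\varphi\leq1$. Let $V=\exp_F^{-1}\psi$ and $V'=\exp_\psi^{-1}F$. These fields vanish on $\partial D_k$. The Jacobi equation gives $|\nabla V|^2+|d\psi-dF|^2\leq C\mathcal I$, where the differentials are compared by parallel transport. By harmonicity of $\psi$ and \eqref{eq:piola},
\[
\int\mathcal I=-\int\langle dF,\nabla V\rangle-\int\langle d\psi,\nabla V'\rangle=\int\langle\cof dF-dF,\nabla V\rangle\leq C\Big(\int e\Big)^{1/2}\Big(\int\mathcal I\Big)^{1/2}.
\]
Hence $\int_{D_k}\dist(d\psi,\SO)^2$ is bounded.

\smallskip\noindent
\emph{Step 2: The limit.} At distance at least one from $\partial D_k$, interior estimates bound all derivatives of $\psi$. By interpolation, $\psi$ is $C^1$-close to $F'$ there. So $\psi$ has an inverse over $\{R+3\leq r\leq R_k-3\}$. On this set, $\psi_*g-g_0$ is uniformly small, and it is bounded in $L^2$ and in every $C^m$.

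Choose base points on $\psi^{-1}\{r=R+5\}$. Curvature is bounded, and so is the injectivity radius at these points from below. Hence a subsequence of the pointed manifolds $X$ converges smoothly to an admissible manifold $Y$. The maps $\psi^{-1}$ converge to a closed embedding of $\cE_{R+5}$ which satisfies the hypotheses of Lemma \ref{lem:decay}. Thus $Y$ is a filling.

\smallskip\noindent
\emph{Step 3: The fundamental group.} The kernel of $\pi_1(N)\to\pi_1(C)$ is normally generated by the fibers of the circle bundles which make up the boundary $N$ of the plumbing. Each fiber is central in the fundamental group of its circle bundle. That group has nonabelian image in $\pi_1(M_k)$, and the homomorphism factors through $\pi_1(X)$ because $F\circ\psi^{-1}$ is homotopic to the inclusion. By Proposition \ref{prop:pinching}, nontrivial elements of $\pi_1(X)$ have cyclic centralizers. So the fibers are null-homotopic in $X$. Coning in the universal cover shows that they bound discs of bounded diameter. Hence they are null-homotopic in $Y$.
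\end{proof}

\section{The geometry of fillings}\label{sec:fillings}

\begin{thm}[Universal depth]\label{thm:depth}
For every $\theta>0$ there is a universal number $r_1=r_1(\theta)$ with the following property. If $Y$ is a filling of a model end $\cE$, then there is a closed embedding $\Psi:\cE_{r_1}\to Y$ whose inverse is $\theta$-isometric and which is homotopic to the inclusion near infinity.
\end{thm}

\subsection{Densities at infinity}

Let $\tilde Y$ be the universal cover of a filling, and let $\tilde N\times[R,\infty)$ be the preimage of $\cE_R$. The manifold $\tilde N$ may be disconnected. For $x\in\tilde Y$ and $y\in\tilde N$ put
\[
\beta_x(y)=\lim_{\rho\to\infty}\big(\rho-d(x,(y,\rho))\big).
\]
In a chart with $\gamma=e^{2w}|dy|^2$ put $u_x=e^{(\beta_x+w)/2}$. The measure $u_x^6\,dy$ is independent of the chart. For the point $p=(y_0,z_0)$ of $\bbH^4$, the corresponding function is
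\[
U_p(y)=\Big(\frac{z_0}{z_0^2+|y-y_0|^2}\Big)^{1/2}.
\]
It satisfies $-\Delta U_p=3U_p^5$, and $m_0=\int_{\bbR^3}U_p^6$ is independent of $p$.

\begin{lem}\label{lem:density}
The function $\beta_x$ is well defined and locally Lipschitz. It satisfies
\[
-\Delta u_x\leq3u_x^5\quad\text{weakly},\qquad\frac1{m_0}\int_{\tilde N}u_x^6\,dy\leq\lim_{t\to\infty}\frac{\vol B(x,t)}{\vol B_{\bbH^4}(t)}\leq1.
\]
\end{lem}

\begin{proof}
In this proof constants may depend on $Y$, $x$ and the chart. Let $d=d(x,\cdot)$. Since $|\nabla r|=1+O(e^{-5r/2})$, the function $d-r$ is bounded near a given point of $\tilde N$.

Let $c$ be the geodesic from $x$ to a point of such a neighborhood. Then $r(c(t))\geq t-C$. We have $\Hess r=g-dr^2+O(e^{-2r})$. So the component $\nu$ of $\nabla r$ normal to $c$ satisfies $(e^r\nu)'=O(e^{-r})$. Therefore $\nu=O(e^{-r})$ and $\nabla d=\nabla r+O(e^{-r})$.

In a standard chart, write $d=-\log z+\phi(y,z)$. We have shown that $\phi$ is Lipschitz up to $z=0$. Hence $\beta_x$ exists, and $u_x$ is the boundary value of $u=e^{-\phi/2}$. The equation $|\nabla d|=1$ reads
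\[
(z\phi_z-1)^2+z^2|\nabla_y\phi|^2=1+O(z^{5/2}),
\]
so $u_z/z$ is bounded.

Far from $x$, the function $d$ is smooth with bounded Hessian, and $\Delta_gd\leq3\coth d$. Thus
\[
\Delta_{g_0}e^{-d/2}\geq-\big(\tfrac54+3e^{-2d}+O(z^{5/2})\big)e^{-d/2}.
\]
Substitute $e^{-d/2}=z^{1/2}u$ and $\Delta_{g_0}=z^2(\Delta_y+\partial_z^2)-2z\partial_z$. We obtain
\[
\Delta_yu+z\partial_z(u_z/z)+3u^5\geq-Cz^{1/2}.
\]
Integrate against a nonnegative test function of $y$, average with respect to $dz/z$ over $[\tau^2,\tau]$, and let $\tau\to0$. The middle term disappears because $u_z/z$ is bounded. This proves the differential inequality.

In the chart, $B(x,t)$ is given by $z>e^{\phi-t}$, and the volume form is asymptotic to $z^{-4}dy\,dz$. So the chart contributes $(\frac13+o(1))e^{3t}\int u_x^6\,dy$ to the volume of $B(x,t)$. The remaining assertion follows from the Bishop--Gromov inequality.
\end{proof}

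We shall use the following consequence of the sharp Sobolev inequality.

\begin{lem}\label{lem:bubble}
Let $u_j\geq0$ be continuous, uniformly bounded functions on balls exhausting $\bbR^3$, with $-\Delta u_j\leq3u_j^5$ and $\int u_j^6\leq m_0$. Then a subsequence converges in $L^6_{\rm loc}$ to a function $u$ which is either $0$ or some $U_p$. Moreover, $\limsup u_j(y_j)\leq u(y)$ whenever $y_j\to y$.
\end{lem}

\begin{proof}
The functions $u_j+C|y|^2$ are subharmonic. This gives convergence and the last assertion. The limit satisfies $-\Delta u\leq3u^5$ and $\int u^6\leq m_0$. Test with $\zeta^2u$, where $\zeta$ is a cutoff function at scale $\rho$. By H\"older's inequality $\int u^2|\nabla\zeta|^2\to0$ as $\rho\to\infty$, so
\[
S\|u\|_6^2\leq\|\nabla u\|_2^2\leq3\|u\|_6^6.
\]
Here $S=3m_0^{2/3}$ is the sharp Sobolev constant, and the extremals are exactly the multiples of the $U_p$ \cite{Tal76,Lieb83}. If $u\neq0$, we get $\int u^6\geq m_0$. So equality holds throughout, and $u=U_p$ for some $p$.
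\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:depth}]
Put $r_*(x)=\max_y\beta_x(y)$ and $\Phi(x)=(y,r_*(x))$, where $y$ is a maximum point.

We first record some properties whose constants may depend on $Y$. Extend $r$ by a constant outside $\cE_R$. Along a path from $x$ to $(y,\rho)$ of length at most $\rho-r(x)+C$, we have $r\geq r(x)+t-C'$ at time $t$. It follows that the maximum is attained. It also follows that far out in the end, $\Phi(x)$ is at bounded distance from $x$. The function $r_*$ is $1$-Lipschitz and descends to $Y$. Its superlevel sets lie within bounded distance of $\cE_R$, so the sets $\{a\leq r_*\leq b\}\subset Y$ are compact. Choosing maximum points measurably, we regard $\Phi$ as a map from $\{r_*\geq0\}\subset Y$ to $\cE$.

\smallskip\noindent
\textbf{Claim.} \emph{For every $\eta$ there is a universal $r_0$ such that $\Phi$ is $\eta$-regular on $\{r_*\geq r_0\}$.}

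\smallskip\noindent
\emph{Proof of the Claim.} Consider any sequence of fillings $Y_j$ of any model ends, with points $x_j\in\tilde Y_j$ such that $r_*(x_j)\to\infty$. Take the standard chart at a maximum point of $\beta_{x_j}$ and dilate it by $e^{r_*(x_j)}$. By \eqref{eq:chart}, in the new chart $u_{x_j}$ is uniformly bounded, $u_{x_j}\leq1+o(1)$ on compact sets, and $u_{x_j}(0)=1$. Lemma \ref{lem:bubble} gives $u_{x_j}\to U_{(0,1)}$.

By Lemma \ref{lem:density}, the asymptotic volume ratio at $x_j$ therefore tends to one. By monotonicity and rigidity in the Bishop--Gromov inequality, $(\tilde Y_j,x_j)$ converges smoothly to $(\bbH^4,x_\infty)$.

We have $|\log(u_x/u_{x'})|\leq d(x,x')/2$, and $\sup|\log(U_p/U_{p'})|=d(p,p')/2$. Hence, along a subsequence, there is a $1$-Lipschitz map $\phi:\bbH^4\to\bbH^4$ such that $u_{x_j'}\to U_{\phi(x')}$ whenever $x_j'\to x'$.

Given $y\in\bbR^3$ and $t>0$, choose $y_j\to y$ with $u_{x_j}(y_j)\to U_{(0,1)}(y)$. Let $x_j'$ be the point at distance $t$ on the ray from $x_j$ to $y_j$. Then $u_{x_j'}(y_j)=e^{t/2}u_{x_j}(y_j)$. So any limit point $x'$ satisfies $U_{\phi(x')}(y)\geq e^{t/2}U_{(0,1)}(y)$. This forces $\phi(x')$ to be the point at distance $t$ on the ray from $(0,1)$ to $y$. Thus $\phi$ maps each closed ball about $x_\infty$ onto a ball of the same radius. A surjective $1$-Lipschitz self-map of a compact metric space is an isometry, so $\phi$ is an isometry.

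It remains to compare $\Phi$ with $\phi$. Let $x_j'\to x'$. By the first paragraph of this proof, applied to $x_j'$, almost all the mass of $u_{x_j'}^6dy$ lies within $\gamma$-distance $O(e^{-r_*(x'_j)})$ of any maximum point of $\beta_{x_j'}$. Almost all of it also lies in a compact part of the dilated chart, since $u_{x_j'}\to U_{\phi(x')}$ and the total mass is at most $m_0$. So the maximum points stay bounded in that chart. By Lemma \ref{lem:bubble} and \eqref{eq:chart}, they converge to the maximum point of $U_{\phi(x')}$, and the values of $u_{x_j'}$ there converge to its maximum. As $U_{(y_0,z_0)}$ has its maximum $z_0^{-1/2}$ at $y_0$, this says that $\Phi(x_j')\to\phi(x')$. Hence $\Phi$ converges to an isometry, uniformly on compact sets. \hfill$\blacksquare$

\smallskip
By Lemma \ref{lem:smooth} we can replace $\Phi$ on $\{r_*\geq r_0\}$ by a nearby $\theta$-isometric map $\Phi'$. Over $\cE_{r_0+2}$ it is a proper local diffeomorphism, hence a finite covering. Far out, the preimage is contained in $\cE_R$ and $\Phi'$ moves points by a bounded distance. Since the injectivity radius of $\cE$ tends to infinity, $\Phi'$ is homotopic to the identity there. So the covering has one sheet, and we let $\Psi$ be its inverse.
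\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
We choose $\delta$ below, using only universal constants. Proposition \ref{prop:pinching} gives (1) for $X_k$ with $k$ large, and $\chi(X_k)\to\infty$.

Suppose that (2) fails for infinitely many $k$. A nonpositively curved Einstein manifold with $\chi\neq0$ is not flat, so it is admissible after scaling. Let $Y$ be the filling from Proposition \ref{prop:limit}. Apply Theorem \ref{thm:depth} with a universal $\theta$ so small that the level sets of $r$ in $\cE_1$ remain strictly convex. We may assume $r_1\geq1$, and we identify $\cE_{r_1}$ with its image under $\Psi$.

\smallskip\noindent
\emph{Step 1: A long product region.} Use Fermi coordinates $(t,\rho,\omega)\in\bbR\times(0,\infty)\times S^2$ about the geodesic $V_1$, with $t=0$ at $o$. The planes $V_{13}$ and $V_{14}$ are given by $\omega=\pm e_3$ and $\omega=\pm e_4$. Let $\Theta_0$ be $S^2$ with the discs of radius $\pi/8$ about these four points removed. Put
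\[
c_1=c_0+3,\qquad\rho_0=r_1+c_1+5,\qquad\rho_a=\rho_0+c_1+1,\qquad\rho_b=\rho_a+1.
\]
Let $T$ be a universal integer, specified in Step 2. Choose $\delta$ so small that $1/\delta>10(T+\rho_b)$, and that $V_{24}$ and $V_{14}$ are within distance $1$ of each other on $B(o,10(T+\rho_b))$.

By Proposition \ref{prop:collars}, the region $[0,T]\times[\rho_0,\rho_b]\times\Theta_0$ then embeds in $Y_0$ near a crossing point, and on it
\[
\rho-c_1\leq r\leq\rho.
\]
Two boundary circles of $\Theta_0$ are meridians of $\Sigma_1$, and two are meridians of $\Sigma_2$. So the induced $(\bbZ/2)^2$-cover $\Theta$ of $\Theta_0$ is connected, with Euler characteristic $-8$ and eight boundary circles. It therefore has genus one. Fix simple closed curves $a,b\subset\Theta$ which meet transversally in a single point $\omega_0$.

The preimage of the region is
\[
\mathcal T=[0,T]\times[\rho_0,\rho_b]\times\Theta\subset\cE_{r_1}.
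\]
In $C\cup\cE$ it lies in the branched cover of a ball about the crossing point, which is again a ball. By Proposition \ref{prop:limit}, the map $\pi_1(\mathcal T)\to\pi_1(Y)$ is trivial. We lift $\mathcal T$ to the Hadamard manifold $\tilde Y$.

Let $\mathcal W\subset\tilde Y$ be the component of the preimage of $\{r>\rho_0\}$ which contains the part $\{\rho\geq\rho_a\}$ of $\mathcal T$. Its boundary is connected. So $\tilde Y\setminus\mathcal W$ is closed, connected and locally convex, and hence convex. It contains the part $\{\rho=\rho_0\}$ of $\mathcal T$.

\smallskip\noindent
\emph{Step 2: Two spheres.} Put $x_t=(t,\rho_0,\omega_0)$. For $c\in\{a,b\}$ let $D(c,t)$ be the singular disc formed by the annulus $\{t\}\times[\rho_0,\rho_c]\times c$ and the geodesic cone from $x_t$ over its inner boundary. By convexity, the cone misses $\mathcal W$. Moreover, $D(c,t)\subset B(x_t,L_0)$ for a universal constant $L_0$ which does not depend on $T$.

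The balls $B(x_t,1/4)$, $t=0,1,\dots,T$, are disjoint, and each has at least the Euclidean volume. By Bishop's inequality, at most a universal number $n_0$ of these points $x_t$ lie within distance $2L_0$ of a given one. Take $T=4n_0$. Then there are $t_1<t_2<t_3<t_4$ for which the balls $B(x_{t_i},L_0)$ are pairwise disjoint. Consider the singular spheres
\begin{align*}
S_a&=D(a,t_1)\cup\big([t_1,t_3]\times\{\rho_a\}\times a\big)\cup D(a,t_3),\\
S_b&=D(b,t_2)\cup\big([t_2,t_4]\times\{\rho_b\}\times b\big)\cup D(b,t_4).
\end{align*}
The four discs are pairwise disjoint. The two cylinders are disjoint, and they miss the cones because they lie in $\mathcal W$. The annuli of $S_a$ miss the cylinder of $S_b$ because $\rho_a<\rho_b$. Finally, the annuli of $S_b$ meet the cylinder of $S_a$ only at $(t_2,\rho_a,\omega_0)$, and they do so transversally.

Thus $S_a$ and $S_b$ have intersection number $\pm1$ in $\tilde Y\cong\bbR^4$. This contradiction shows that (2) holds for all large $k$.
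\end{proof}

\end{document}
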